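\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}

\begin{document}

\title{Packing minor-closed families with $O(\Delta)$ extra vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Packings, minor-closed families, absorption}
\subjclass[2020]{05C70 (primary), 05C51 (secondary)}

\begin{abstract}
Messuti, R\"odl, and Schacht proved that bounded degree graphs from a non-trivial minor-closed class, with at most $n$ vertices each and at most $\binom n2$ edges altogether, pack into a complete graph on $n+o(n)$ vertices. We show that $n+O(\Delta)$ vertices suffice, where $\Delta$ is the largest degree that occurs. There is no restriction on $\Delta$ or $n$, and the error term is optimal up to a constant factor. The result extends to every class that contains no $1$-subdivisions of dense graphs.
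\end{abstract}

\maketitle

\section{Introduction}

A sequence of graphs $(F_1,\dots,F_t)$ \emph{packs} into a graph $H$ if $H$ contains pairwise edge-disjoint copies of $F_1,\dots,F_t$. Much of the work on packing large sparse graphs goes back to the following conjecture of Gy\'arf\'as~\cite{GL}.

\begin{conj}
If $T_i$ is a tree on $i$ vertices for each $i\in[n]$, then $(T_1,\dots,T_n)$ packs into $K_n$.
\end{conj}

B\"ottcher, Hladk\'y, Piguet, and Taraz~\cite{BHPT} obtained an approximate version for trees of bounded degree. It was extended to minor-closed classes in~\cite{MRS}.

\begin{thm}[Messuti, R\"odl, and Schacht]\label{mrs}
Fix $\varepsilon>0$, $\Delta\in\mathbb N$, and a non-trivial minor-closed class $\cG$, and let $n$ be sufficiently large. Graphs from $\cG$ with at most $n$ vertices each, maximum degree at most $\Delta$, and at most $\binom n2$ edges in total pack into $K_{(1+\varepsilon)n}$.
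\end{thm}

Ferber, Lee, and Mousset~\cite{FLM} allowed the graphs to span the host, and Kim, K\"uhn, Osthus, and Tyomkyn~\cite{KKOT} treated all graphs of bounded degree. Ferber and Samotij~\cite{FS} packed trees of large degree. For complete hosts these results are contained in the following theorem from~\cite{ABHP}.

\begin{thm}[Allen, B\"ottcher, Hladk\'y, and Piguet]\label{abhp}
For all $\varepsilon>0$ and $D$ there is $c>0$ such that, for large $n$, any $D$-degenerate graphs with at most $n$ vertices each, maximum degree at most $cn/\log n$, and at most $(1-\varepsilon)\binom n2$ edges in total pack into $K_n$.
\end{thm}

All these theorems need $\varepsilon n^2$ spare edges. Perfect packings have been found for families with additional structure. These include trees~\cite{JKKO,MPS}, $2$-factors~\cite{GJKKO,KS}, and families with many leaves~\cite{ABCT} or many bare paths~\cite{ABCHPT} in members that are far from spanning. Those results do not cover, for instance, an arbitrary sequence of planar triangulations.

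We remove the bound on the degrees from Theorem~\ref{mrs} and determine the order of the error term.

\begin{thm}\label{minor}
For every non-trivial minor-closed class $\cG$ there is an integer $C$ such that the following holds for all positive integers $n$, $\Delta$, and $t$. If $F_1,\dots,F_t\in\cG$ satisfy
\begin{enumerate}
\item[(a)] $\Delta(F_i)\le\Delta$ and $v(F_i)\le n$ for all $i$, and
\item[(b)] $\sum_i e(F_i)\le\binom n2$,
\end{enumerate}
then $(F_1,\dots,F_t)$ packs into $K_{n+C\Delta}$.
\end{thm}

Thus a constant number of extra vertices suffices in Theorem~\ref{mrs}, and its original conclusion holds for all $\Delta\le\varepsilon n/C$. Already for forests, the term $C\Delta$ has the right order in the whole range of $\Delta$.

\begin{prop}
Let $\Delta\ge5$. Of any two consecutive positive multiples of $\Delta+1$, at least one is a number $n$ for which there are forests satisfying \textup{(a)} and \textup{(b)} that do not pack into $K_{n+j}$ for any $0\le j<(\Delta-16)/20$.
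\end{prop}

\begin{proof}
The two values of $x=(n-1)/(2\Delta)$ differ by $\frac12+\frac1{2\Delta}$. So we can choose $n$ such that $x$ is at distance at least $1/5$ from $\mathbb Z$. Take $t=\lfloor(\Delta+1)x\rfloor\le n$ copies of the $n$-vertex forest whose components are stars $K_{1,\Delta}$. They have between $\binom n2-n$ and $\binom n2$ edges.

Suppose they pack into $K_{n+j}$. Let $m_v$ count the copies missing $v$, and let $s_v$ count the unused edges at $v$. Then $\sum m_v=tj$ and $\sum s_v\le2j(n+j)+2n$, so $m_v+s_v\le3j+2$ for some $v$. The degree of $v$ gives $n+j-1\equiv t-m_v+s_v\pmod{\Delta-1}$. As $n-1-t=\lceil(\Delta-1)x\rceil$, we get $(\Delta-1)/5\le4j+3$.
\end{proof}

\section{Main technical result}

Our proof uses only the following consequence of excluding a minor.

\begin{dfn}
A graph $F$ is \emph{$D$-sparse} if every graph that has a subdivision in $F$, with each edge subdivided at most once, is $D$-degenerate.
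\end{dfn}

By Mader's theorem~\cite{Ma}, a class that excludes a minor, or just a topological minor, consists of $D$-sparse graphs for some $D$. The same holds for every class of bounded expansion, and in particular for all graphs of a given bounded degree. Theorem~\ref{minor} holds, with the same deduction, for each of these classes. We do not obtain it for all degenerate graphs, and our graphs do not span the host, so Theorem~\ref{abhp} is not a special case.

Given $D,K,\Delta$, and $n$, a \emph{guest} is a $D$-sparse graph $F$ without isolated vertices such that $\Delta(F)\le\Delta$ and $n/4\le v(F)\le n-K\Delta$.

\begin{thm}\label{main}
For every $D$ there are $K,C'\in\mathbb N$ and $0<\delta_0<1/(2K)$ such that, whenever $1\le\Delta\le\delta_0n$, every sequence of guests with $\binom n2-K\Delta n/2\pm n$ edges in total packs into $K_{n+C'\Delta}$.
\end{thm}

To deduce Theorem~\ref{minor}, put $n'=\max\{n+K\Delta,\lceil\Delta/\delta_0\rceil\}$. Then $\binom n2\le\binom{n'}2-K\Delta n'/2$. Delete all isolated vertices, which can be put back at the end. Add single edges as new members until there are $\lfloor\binom{n'}2-K\Delta n'/2\rfloor$ edges. As long as two members have fewer than $n'/4$ vertices, replace them by their disjoint union. If one such member remains, enlarge it by a matching. Disjoint unions of $D$-sparse graphs are $D$-sparse, so Theorem~\ref{main} applies with $n'$ in place of $n$.

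From now on $V$ is the vertex set of $K_n$ and $\delta=\Delta/n$. We write $x\ll y$ if $x$ is sufficiently small in terms of $y$. The even integer $K$ is chosen after all other constants, and $\delta_0$ after $K$. \emph{Implicit constants never depend on $K$, $\Delta$, or $n$.} The terms $o(\cdot)$ and ``with high probability'' (w.h.p.) refer to $\delta\to0$, which forces $n\to\infty$. We ignore inessential rounding.

We often use Freedman's inequality~\cite{Fr}. Consider a martingale that starts at $0$, has increments bounded by $R$, and has conditional variances summing to at most $\sigma^2$. It ever leaves $(-x,x)$ with probability at most $2\exp(-x^2/(2\sigma^2+2Rx))$. In particular, if adapted variables in $[0,R]$ have conditional means summing to at most (at least) $m$, then their sum exceeds (falls below) $m$ by a fixed factor with probability at most $2e^{-\Omega(m/R)}$.

In Section~\ref{sec:proof} we state three lemmas and derive Theorem~\ref{main} from them. Sections~\ref{sec:dev} and~\ref{sec:one} provide the structural and probabilistic tools. The three lemmas are proved in Sections~\ref{sec:bulk}--\ref{sec:abs}.

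\section{Proof of the main result}\label{sec:proof}

A function $\ell$ on $V$ is \emph{balanced} if $\sum_v|\ell(v)-\bar\ell|=O(\Delta n)$, where $\bar\ell$ is its mean. Some guests will be embedded in such a way that certain of their edges can be chosen later.

\begin{dfn}
Let $k$ be the absolute constant fixed in Section~\ref{sec:abs}. A \emph{job} is a triple $(A,B,f)$, where $A,B\subseteq V$ are disjoint and non-empty, $|A|+|B|\le k$, and $f$ is the degree function of a bipartite graph with classes $A$ and $B$. Every such graph is a \emph{filling} of the job.

A \emph{batch} is a set of jobs with the same $A$, the same $f|_A$, the same multiset of values of $f$ on $B$, and pairwise disjoint sets $B$. A family of jobs is \emph{$\nu$-tidy} if every vertex lies in at most $\nu n$ jobs, and the family splits into batches so that every vertex lies in the set $A$ of at most $\delta^{-1/2}$ batches.
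\end{dfn}

Let $\eta\ll\gamma\ll\beta\ll1/D$. Put each edge of $K_n$ independently into one of the graphs $R$, $H$, $H'$, $G_0$, $G_1$, with probabilities $\gamma$, $\beta$, $\beta$, $\eta$, and $1-\gamma-2\beta-\eta$. The first lemma provides jobs that can take up any regular leftover in $R$. It is an analogue of the omni-absorbers of Delcourt and Postle~\cite{DP}.

\begin{lem}\label{absorber}
W.h.p.\ there is $R^*\subseteq R$ with $e(R\setminus R^*)\le\Delta n$ and $\Delta(R\setminus R^*)=o(n)$ such that the following holds whenever $R^*$ has a $2r$-factor. There are $H_0\subseteq H$ and a $3\sqrt\gamma$-tidy family $\cJ$ such that, for every $2r$-factor $R'$ of $R^*$, the jobs in $\cJ$ have edge-disjoint fillings in $H_0\cup R'$ that cover all but $O(\Delta n)$ edges of this graph.
\end{lem}

The second lemma lets a small proportion of the guests carry out the jobs.

\begin{lem}\label{jobs}
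Let $\nu\ll\mu\ll\rho,1/D$. W.h.p.\ $G=G(n,\rho)$ has the following property. Suppose we are given a $\nu$-tidy family $\cJ$ and guests with $m$ edges in total, where $\mu n^2/3\le m\le\mu n^2$. Then there are $G'\subseteq G$ and $\cJ'\subseteq\cJ$ with $|\cJ\setminus\cJ'|=O(\Delta n)$ such that adding to $G'$ any one filling of each job in $\cJ'$ gives a multigraph that decomposes into the guests. The degrees of this multigraph are balanced and at most $\sqrt\mu\,n$. Guest vertices of degree above $20D$ contribute at most $1.3m/n$ to each of these degrees.
\end{lem}

The third lemma packs most of the guests. The graph $\Gamma$ in it need not be quasirandom.

\begin{lem}\label{bulk}
W.h.p.\ the following holds. Let $\Gamma\subseteq H\cup H'$ have balanced degrees and at most $\beta n^2/3$ edges, and let $G_*=(H\cup H')\setminus\Gamma$. Any guests with at most $e(G_1)+e(G_*)-\eta n^2$ edges in total pack into $G_0\cup G_1\cup G_*$ so that their union has balanced degrees.
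\end{lem}

We also need a simple criterion for a regular factor.

\begin{lem}\label{factor}
Let $\xi\ll\gamma$. W.h.p.\ the following holds for all $R'\subseteq R$ with $\Delta(R\setminus R')\le\xi n$, all integers $r$, and all $\bar s>0$. If $s(v)=\deg_{R'}(v)-2r$ satisfies $\bar s/2\le s(v)\le\xi n$ for all $v$ and $\sum_v|s(v)-\bar s|\le\xi\bar sn$, then $R'$ has a $2r$-factor.
\end{lem}

\begin{proof}
Let $Q\subseteq R'$ be a largest subgraph with $\deg_Q\le s$. It suffices to show that $\deg_Q=s$. Suppose not. Since $\sum s(v)$ is even, there are unsaturated vertices $u$ and $v$, where $u=v$ is allowed if two edges are missing there. Their other neighbours in $R'\setminus Q$ are saturated. Choose disjoint sets $U_1$ and $V_1$ of $\gamma n/3$ such neighbours of $u$ and $v$, respectively.

The $Q$-degrees in any set $S$ sum to at most $\bar s|S|+\xi\bar sn$. So $N_Q(U_1)$ and $N_Q(V_1)$ have at least $\gamma n/7$ vertices each. W.h.p.\ any two such sets are joined by at least $\gamma^3n^2/200$ edges of $R$. Hence they are joined by an edge $u_2v_2$ of $R'\setminus Q$ that avoids $u$ and $v$. This gives an alternating trail $uu_1u_2v_2v_1v$ along which $Q$ can be enlarged, a contradiction.
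\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Choose
\[
\eta\ll\mu_3\ll\gamma\ll\mu_1\ll\beta\ll1/D
\qquad\text{and}\qquad r=\lfloor(\gamma-\mu_3)n/2\rfloor .
\]
Fix an outcome of the random partition in which all degrees are within $o(n)$ of their means and the lemmas hold, with Lemma~\ref{jobs} holding for both $H'$ and $R$. Lemma~\ref{factor}, with $\xi=2\sqrt{\mu_3}$ and $\bar s=\mu_3n$, shows that $R^*$ has a $2r$-factor. Let $H_0$ and $\cJ$ be given by Lemma~\ref{absorber}.

\smallskip\noindent\textbf{The absorbing guests.}
Apply Lemma~\ref{jobs} in $H'$ to $\cJ$ and to guests with $m_1=(\mu_1/2+o(1))n^2$ edges. We obtain $G'$ and $\cJ'$. Put $\Gamma=H_0\cup G'$. The sum of the degree functions of the jobs in $\cJ'$ differs from $\deg_{H_0}+2r$ by $O(\Delta n)$ in the $\ell^1$-norm. So $\Gamma$ has balanced degrees and
\begin{equation}\label{eq:gamma}
e(\Gamma)=m_1-rn+O(\Delta n).
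\end{equation}

\smallskip\noindent\textbf{The bulk.}
Apply Lemma~\ref{bulk} to a maximal set of further guests that obeys its bound on the number of edges. By~\eqref{eq:gamma}, the remaining guests have $m_3=(\mu_3+3\eta+o(1))n^2/2$ edges. The graph $Q$ of unused edges in $G_0\cup G_1\cup G_*$ has $(3\eta/2+o(1))n^2$ edges, and $\deg_Q+\deg_R$ is balanced. So only $O(\Delta)$ vertices have degree above $4\eta n$ in $Q$. We discard the edges of $Q$ at these vertices.

\smallskip\noindent\textbf{Covering the leftover.}
Orient $Q$ arbitrarily and regard each arc $uv$ as the job $(\{u\},\{v\},1)$. This family is $4\eta$-tidy. Apply Lemma~\ref{jobs} to it in $R$, with all remaining guests, which we call the \emph{last guests}.

Let $R'$ consist of the edges of $R^*$ that are still unused. Up to $O(\Delta n)$ edges, $K_n$ is the disjoint union of $\Gamma$, the bulk, the last guests, and $R'$. So $R'$ has balanced degrees. By~\eqref{eq:gamma} it has $rn+K\Delta n/2+O(\Delta n)$ edges. Thus $s(v)=\deg_{R'}(v)-2r$ satisfies
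\begin{equation}\label{eq:s}
\sum_v|s(v)-K\Delta|=O(\Delta n).
\end{equation}

\smallskip\noindent\textbf{The extra vertices.}
While some $v$ has $s(v)<K\Delta/2$, we \emph{evict} a vertex of a last guest from $v$ and return its edges in $R^*$ to $R'$. At such a $v$ at least $0.99\mu_3n$ edges of $R^*$ are in use. Guest vertices of degree above $20D$ placed at $v$ account for at most $0.7\mu_3n$ of them. Hence there are at least $\mu_3n/(100D)$ \emph{candidates}, that is, guest vertices placed at $v$ that have degree at most $20D$ and use an edge of $R^*$. The images of their neighbourhoods are disjoint.

Each eviction of a candidate raises $s(v)$, so by~\eqref{eq:s} there are $O(\Delta n)$ evictions. Call a guest \emph{saturated} if it has lost $C''\Delta$ vertices. Call a host vertex saturated if it carries neighbours of $C''\Delta$ evicted vertices. There are $O(n/C'')$ saturated guests and host vertices. For a large constant $C''$ we can therefore always evict a candidate that lies in an unsaturated guest, has no neighbour on a saturated vertex, and is not among the at most $C''\Delta$ candidates adjacent to an evicted vertex.

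As in the treatment of the separators in~\cite{MRS}, we place the evicted vertices greedily on new vertices. Two of them conflict if they belong to the same guest or have neighbours on the same host vertex. Each has at most $(20D+1)C''\Delta$ conflicts, so $O(\Delta)$ new vertices suffice.

\smallskip\noindent\textbf{Absorption.}
Now $K\Delta/2\le s(v)\le2\mu_3n$ for all $v$, and~\eqref{eq:s} still holds with a constant independent of $K$. For large $K$, Lemma~\ref{factor} gives a $2r$-factor of $R'$. By Lemma~\ref{absorber} the jobs in $\cJ'$ have edge-disjoint fillings in $H_0\cup R'$. Together with $G'$ these fillings decompose into the absorbing guests. \qed

\section{Sunflowers and devices}\label{sec:dev}

A guest is $D$-degenerate, so at least half of its vertices have degree at most $4D$. For every guest we can therefore fix a \emph{base degree} $d\in[4D]$ and an independent set $I$ of $\Omega(n)$ vertices of degree $d$.

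Permuting the images of some vertices of $I$ changes the edges used by the guest, but not the degrees. We shall combine such permutations in several guests so that almost all changes cancel.

\begin{dfn}
An \emph{$h$-device} for a job $(A,B,f)$ consists of a set of \emph{pins} containing $A$, a disjoint set of \emph{seats} containing $B$, and a list of \emph{classes}. The elements of $A\cup B$ are the \emph{terminals}. A class consists of pairwise disjoint $h$-sets of pins, called \emph{petals}, and equally many distinct seats. A \emph{state} matches the petals of each class to its seats. Its multigraph joins each seat to all pins of every petal matched to it. We require:
\begin{enumerate}
\item[(i)] any two petals share at most one pin, and each petal contains at most one terminal;
\item[(ii)] there is a simple graph $J_0$ without edges between $A$ and $B$ such that, for every filling $J$, some state has multigraph $J_0\cup J$.
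\end{enumerate}
\end{dfn}

\begin{lem}\label{device}
There is $T=T(D)$ such that, for all $h\in[4D]$, every job has an $h$-device with at most $T$ pins, seats, and classes.
\end{lem}

\begin{proof}
Suppose first that the fillings are the perfect matchings between $\{a_1,\dots,a_j\}$ and $B$. Take a prime $s>\max\{h,j\}$. Class $i\in\mathbb Z_s$ has seat set $B$ and the petals
\[
P_{i,l}=\{(x,i+xl):x\in[h]\}\subseteq[h]\times\mathbb Z_s,\qquad l\in[j],
\]
where the point $(1,0)$, if it occurs in $P_{i,l}$, is replaced by $a_l$. The petals of a class are disjoint, and (i) holds. For fixed $l$ the petals $P_{i,l}$ partition the set formed by $a_l$ and all points other than $(1,0)$. To realise a matching, give all petals $P_{i,l}$ the seat that is matched to $a_l$.

In general, a filling is an induced subgraph of a $k$-regular bipartite graph of bounded order. The same added vertices and edges make every other filling $k$-regular as well. By K\H{o}nig's theorem each of these graphs splits into $k$ perfect matchings. So we take $k$ devices of the first kind on its two vertex classes, with their other pins disjoint.
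\end{proof}

A \emph{sunflower of weight $m$} in a guest consists of a \emph{core} $Q$, disjoint \emph{petals} $P_1,\dots,P_T$ outside $Q$, and, for each $l\in[T]$, a set of $m$ vertices of $I$ with neighbourhood exactly $Q\cup P_l$. These vertices are its \emph{tokens}. Note that $m\le\Delta$.

\begin{lem}\label{sunflower}
There is $c=c(D)>0$ such that every guest has a family of sunflowers with the following properties. The weights are powers of two and sum to at least $cn$. All petals have the same size $h\ge1$. They are pairwise disjoint, pairwise non-adjacent, and disjoint from all cores.
\end{lem}

\begin{proof}
Join two vertices outside $I$ if they have a common neighbour in $I$. Each vertex of $I$ accounts for at most $\binom d2$ of these edges, so by $D$-sparseness the resulting graph is $d^2D$-degenerate. Counting its cliques, we see that the neighbourhoods of the vertices of $I$ have $O(|Y|)+1$ different intersections with any set $Y$.

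For each such neighbourhood $e$, let its weight $m(e)$ be the largest power of two not exceeding the number of vertices of $I$ with neighbourhood $e$. The total weight is $\Omega(n)$. Fix rapidly increasing constants $1\le t_0<\dots<t_{d+1}$. For each $e$ there is $j\le d$ such that no vertex of $e$ has degree in $(t_jm(e),t_{j+1}m(e)]$. The petal of $e$ consists of its vertices of degree at most $t_jm(e)$, and the other vertices form its core. We keep only the sets with one value of $j$ and one petal size $h$, chosen so that their total weight $W$ is $\Omega(n)$.

For weight $m$ the cores lie in $Y_m=\{y:\deg y>t_{j+1}m\}$. Hence
\begin{equation}\label{eq:cores}
\sum_m m\cdot\#\{\text{cores for weight }m\}\le\sum_m m\bigl(O(|Y_m|)+1\bigr)\le O(n/t_{j+1})+2\Delta ,
\end{equation}
with implicit constants depending only on $D$. In particular $h\ge1$.

The sets that meet the petal of $e$ have total weight at most $dt_jm(e)$. Sample each set with probability $1/(2dt_j)$, and delete those that meet the petal of another sampled set. The expected remaining weight is at least $W/(4dt_j)$. The remaining petals are disjoint, so the graph that records which of them are adjacent is $2dD$-degenerate. Keep the heaviest class of a proper $(2dD+1)$-colouring of it. Finally, form groups of $T$ sets with equal weight and equal core. By~\eqref{eq:cores} and the choice of $t_{j+1}$, incomplete groups carry at most half of the weight.
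\end{proof}

A \emph{team} is a list of $T$ guests with the same $h$. A \emph{kit} of weight $m$ consists of one sunflower of weight $m$ from the family of each member. Different kits use different sunflowers.

\begin{lem}\label{teams}
In any set of guests, all but $O(\sqrt n)$ can be divided into teams, each of which has kits of total weight at least $cn/8$.
\end{lem}

\begin{proof}
Cover the possible weights by four windows of $\lambda=\lceil\frac14\log_2n\rceil+1$ consecutive powers of two. For each guest choose a window that carries weight at least $cn/4$. Let $w_m$ be the total weight of its sunflowers of weight $m$. There are integers $0\le j_m\le8\lambda w_m/(cn)$, indexed by this window, with $\sum j_m=\lambda$. The number of possibilities for $h$, the window, and $(j_m)$ is $O(4^\lambda)=O(\sqrt n)$. Any $T$ guests with the same data form a team as required.
\end{proof}

\section{Embedding one guest}\label{sec:one}

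We use the random greedy algorithm of~\cite{ABHP}, which finishes each embedding by a matching in a reserved graph. When $\delta$ is constant, some common neighbourhoods become atypical, so we analyse the algorithm under hypotheses that allow exceptions.

\subsection{The algorithm}
Fix $L$ and $p$, let $a\ll\zeta\ll\theta\ll p,1/L,1/D$, and let $C_1\ge1/a$ be a constant. Until the end of Section~\ref{sec:marg}, implicit constants depend only on $D$, $L$, $p$, and $\theta$.

\smallskip\noindent\textbf{The host.}
We are given a set $U$ of $N\ge n-C_1\Delta/2$ \emph{active} vertices and at most $L$ edge-disjoint graphs $G_c$, called \emph{colours}, with nominal densities $p_c\ge p$. Two colours are called $0$ and $1$, and another may be called $*$.

A \emph{query} $S$ is a set of at most $L$ active vertices $u$, each with a colour $c(u)$, where $*$ occurs at most once. Put $N(S)=\bigcap_{u\in S}N_{G_{c(u)}}(u)$ and $\pi(S)=\prod_{u\in S}p_{c(u)}$. The query is \emph{good} if $|N(S)\cap U|=(\pi(S)\pm a)N$, and \emph{bad} otherwise. Some edges of $G_0$ are marked as \emph{used}; they still count in queries. We assume the following.
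\begin{enumerate}
\item[(H1)] All queries in colour $0$ alone are good. Each vertex has at most $\sqrt\theta\,n$ used edges.
\item[(H2)] For each $u\in U$, at most an $a$-fraction of the $L$-subsets of $U$ containing $u$ include a bad query, and at most a $\delta$-fraction include a bad query without $*$.
\end{enumerate}

\smallskip\noindent\textbf{The guest.}
Add isolated vertices to the guest $F$ until it has $n-C_1\Delta$ vertices, and choose $X\subseteq I$ with $|X|=\theta n$. Sort the vertices whose degree is not $d$ by degree, and deal them cyclically into $1/\zeta$ piles. Choose a pile uniformly at random and \emph{double} its vertices, that is, blow each of them up into two non-adjacent twins. This adds at most $\zeta n+1$ vertices and $6\zeta e(F)+3\Delta$ edges.

Let $F^\circ$ be the resulting graph with $X$ removed. It is given with an order. The earlier neighbours of a vertex are its \emph{parents}, and all neighbours of a vertex of $X$ count as its parents. We assume that no vertex has more than $L/3$ parents, and that $L\ge3k$. The edges at $X$ have colour $0$, and those of $F^\circ$ have colour $1$ or $*$. A vertex has at most one parent in colour $*$. If it has one, it is neither doubled nor a parent.

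\smallskip\noindent\textbf{The run.}
The first $\theta n/2$ steps embed dummy vertices without parents. Their images form a uniformly random set $W_0$ of spare positions, all initially \emph{free}. The remaining steps embed $F^\circ$ in order. We identify each vertex with the number of its step and write $\varphi$ for the embedding.

At step $x$, let $C_x\subseteq U$ be the common neighbourhood of the images of the parents, in the prescribed colours, and let $\pi_x$ be the corresponding product of densities. Let $W_x$ be the set of active vertices not taken in an earlier ordinary step. If $|C_x\cap W_x|\ge\theta^2n$, the step is \emph{ordinary} and $\varphi(x)$ is uniform in $C_x\cap W_x$. Otherwise $x$ is \emph{diverted}. In that case $\varphi(x)$ is uniform among the free vertices of $W_0$ joined to the images of all parents by unused edges of $G_0$, and it ceases to be free.

The run \emph{fails} if more than $\theta^2n$ vertices of $W_0$ cease to be free. It also fails if some good query without $*$ has fewer than $p^L\theta n/4$ common neighbours in $W_0$ via unused edges, which has probability $e^{-\Omega(n)}$. After a failure, diverted vertices are placed uniformly in $W_0$, merely to keep the process defined. Thus every step takes any given vertex with conditional probability $O(1/n)$.

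Say that $x\in X$ \emph{fits} $w$ if $w$ is joined to the images of all parents of $x$ by unused edges of $G_0$. Let $W_{\rm end}$ be the set $W_x$ after the last step. The run \emph{succeeds} if it does not fail and the following holds.
\begin{enumerate}
\item[(S)] Let $X'\subseteq X$ and $W\subseteq U$ satisfy $|X\setminus X'|\le\theta^2n$, $|W\triangle(W_0\cup W_{\rm end})|\le2\theta^2n$, and $|W|\ge|X'|+C_1\Delta/2$. Then the vertices of $X'$ can be matched to vertices of $W$ that they fit.
\end{enumerate}
After a successful run we may keep either twin of each doubled vertex and complete the embedding of $F$ by~(S).

\smallskip\noindent\textbf{The team variant.}
In Section~\ref{sec:jobs} colour $*$ is absent and all queries are good. There the members of a team are run in an interleaved order with a common set $W_0$. Each member has its own two colours in the roles of $0$ and $1$, and success means success for all members.

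Before $W_0$ is chosen, a random choice determines a set $Z$ of guest vertices. These are always diverted and are placed in $W_0$ by a separate rule. The same choice determines an upper bound, of mean $O(an)$, on the number of free vertices that this rule takes up. We require that
\begin{equation}\label{eq:Z}
\PP(z\in Z)=O(a)\quad\text{and}\quad\PP(z\in Z,\ \varphi(z)=v)=O(a/n)\qquad\text{for all }z,v .
\end{equation}
We analyse both versions together, with $Z=\varnothing$ in the basic one.

\subsection{The distribution of the embedding}\label{sec:marg}
For twins $x,y$ put $\varrho(u,v)=1$. For an edge $xy$ of $F^\circ$ of colour $c$ put $\varrho(u,v)=\one[uv\in G_c]/p_c$.

\begin{lem}\label{one}
For every choice of the doubled vertices, the run succeeds with probability $1-O(a)$. Conditioned on success, for all $x\in V(F^\circ)$, all $u\in U$, and every twin or neighbour $y$ of $x$ in $F^\circ$,
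\begin{gather}
\PP(\varphi(x)=u)=(1\pm O(a))/N,\label{eq:m1}\\
\sum_{v\in U}\Bigl|\PP\bigl(\varphi(x)=u,\ \varphi(y)=v,\ \text{neither is diverted}\bigr)-\frac{\varrho(u,v)}{N^2}\Bigr|=O(a/N).\label{eq:m2}
\end{gather}
\end{lem}

By (H2), all queries with one vertex are good. So the lemma also implies that the event ``$\varphi(x)=u$, and $x$ or $y$ is diverted'' has probability $O(a/N)$.

\begin{proof}
We study a slightly more general run, in which up to two steps are \emph{forced}. A forced step takes a prescribed target vertex, and the other ordinary steps avoid the targets. This changes the law of each unforced step by $O(1/n)$ in total variation. Among the $L$-subsets of $U$ that contain the targets, let $\kappa$ be the fraction that include a bad query, and $\kappa'$ the fraction that include one without $*$. Put $\hat a=a+\kappa$.

Let $\omega_z=(1+\deg z)/n$, with degrees taken after doubling. Then $\omega_z=O(\delta)$ and $\sum\omega_z=O(1)$. Put $w_x=1-(x-1)/N\ge\theta/3$ and
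\[
B_x=\max_C\bigl||C\cap W_x|-w_x|C|\bigr|/N .
\]
Here $C$ ranges over the polynomially many sets $N(S)\cap U$ and their intersections with the neighbourhood of one vertex in the graph of used edges.

Let $b_z(w)$ indicate that one of the following holds: $z\in Z$; the images of the parents of $z$ and the vertex $w$ are not all distinct; or these vertices together with the targets include a bad query. Let $b_z$ be the same indicator with $w$ omitted. Either there are no bad queries, or all unforced steps have conditional point probabilities $O(1/n)$. Hence $\E b_z=O(\hat a)$, and the average of $\E b_z(w)$ over $w$ is $O(\hat a)$. For a target $w$ we have $b_z(w)=b_z$ up to the step that takes $w$.

For $w\in U$ put $h_z(w)=\one[w\in C_z]/|C_z\cap W_z|$ if the algorithm would make an ordinary step at $z$, and $h_z(w)=0$ otherwise. The definitions give
\begin{equation}\label{eq:h}
h_z(w)=\frac{\one[w\in C_z]}{\pi_zw_zN}\pm\frac{O(a+B_z+b_z)}n .
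\end{equation}
For unforced $z$ they also give
\begin{equation}\label{eq:land}
\PP\bigl(\varphi(z)\in N(S)\mid\text{past}\bigr)=\pi(S)\pm O(a+B_z),
\end{equation}
provided that $z\notin Z$, that the query of the parents is good and disjoint from $S$, and that its union with $S$ is a good query. Indeed, the step is then ordinary unless $B_z=\Omega(1)$, and in that case both estimates are trivial.

\smallskip\noindent\emph{The unoccupied vertices.}
Put $\Lambda_x(w)=|\sum_{y<x}h_y(w)+\ln w_x|$. For fixed $C$, the process
\[
\sum_{w\in C\cap W_x}\ \prod_{y<x}(1-h_y(w))^{-1}
\]
has bounded increments and is a martingale, up to a total drift of $O(1)$ caused by forcing. Each product equals $1/w_x\pm O(\Lambda_x(w)+1/n)$. Freedman's inequality and a union bound over $C$ yield
\begin{equation}\label{eq:B}
\E B_x=O\Bigl(a+\frac1N\sum_w\E\Lambda_x(w)\Bigr).
\end{equation}

Fix $x$ and $w$. If $y$ has parents $z_1<\dots<z_j$, joined to it in colours $c_i$, put $J_i=\one[w\varphi(z_i)\in G_{c_i}]/p_{c_i}$. Then
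\begin{equation}\label{eq:tele}
\one[w\in C_y]/\pi_y-1=\sum_iJ_1\cdots J_{i-1}(J_i-1).
\end{equation}
Multiply by $1/(w_yN)$, sum over $y<x$, and collect the terms according to $z=z_i$. The term of $z$ is determined at step $z$ and has size $O(\omega_z)$. A parent has no parent in colour $*$, so~\eqref{eq:land} applies. For unforced $z$ it shows that this term has conditional mean $O(\omega_z(a+B_z+b_z(w)))$. The martingale part of the sum has second moment $O(\sum\omega_z^2)=O(\delta)$, and the forced steps contribute $O(\delta)$.

Since $\sum_{y<x}1/(w_yN)=-\ln w_x+O(1/n)$, it follows with~\eqref{eq:h} that
\[
\E\Lambda_x(w)=O\Bigl(a+\sum_{z<x}\omega_z\,\E\bigl(B_z+b_z(w)\bigr)\Bigr).
\]
Together with~\eqref{eq:B} and the discrete Gronwall inequality this gives
\begin{equation}\label{eq:gron}
\E B_x=O(\hat a)\ \text{ for all }x,\qquad
\E\Lambda_x(w)=O(\hat a)\ \text{ if $x$ is forced to take $w$}.
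\end{equation}
Thus each vertex is diverted with probability $O(\hat a)$, and the run fails with probability $O(\hat a)$.

\smallskip\noindent\emph{Completion.}
Call $w\in U$ \emph{poor} if fewer than $p^L\theta n/3$ vertices of $X$ fit it. We consider two quantities. The first is the sum of~\eqref{eq:tele} over $y\in X$, divided by $n$. The second is the number of edges $zy$ with $y\in X$ for which $w\varphi(z)$ is a used edge, again divided by $n$. In the situation of~\eqref{eq:land}, the edge $w\varphi(z)$ is used with conditional probability at most $2\sqrt\theta p^{-L}+O(a+B_z)$. So the first quantity is $0$ and the second is at most $2L\theta^{3/2}p^{-L}$, in each case up to a martingale of second moment $O(\delta)$ and an error
\[
O\Bigl(a+\sum_z\omega_z(B_z+\one[z\in Z])+\sum_z\omega_zb'_z(w)\Bigr).
\]
Here $b'$ is defined like $b$, but it ignores $Z$ and the queries with $*$. If all these errors are below $\theta^2$, then $w$ is not poor.

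The first sum does not depend on $w$, and it is small enough with probability $1-O(\hat a)$. The expected number of $w$ for which one of the martingales or the second sum is too large is $O((\delta+\kappa')n)$. Hence there are at most $C_1\Delta/2$ poor vertices, except with probability
\begin{equation}\label{eq:fail}
O\bigl(\hat a+a\kappa'/\delta\bigr).
\end{equation}

With the same exceptional probability, $B_{\rm end}\le\theta^3$ and $W_0$ meets every set $C$ in its expected size up to $o(n)$. We show that (S) then holds. Let $X'$ and $W$ be as in (S). By (H1), each $x\in X$ fits $(\pi_x\pm\theta^{2/5})|W|$ vertices of $W$. Any $x,x'\in X$ with disjoint neighbourhoods both fit $(\pi_x\pi_{x'}\pm\theta^{2/5})|W|$ of them.

Suppose $A\subseteq X'$ violates Hall's condition, and let $A'\subseteq W$ consist of the vertices that no member of $A$ fits. Then $|A|=\Omega(n)$ and $|A'|>|X'\setminus A|+C_1\Delta/2$. So $A'$ contains a vertex that is not poor, and therefore $|A'|\ge|X'\setminus A|\ge p^L\theta n/4$. Only $O(\Delta|A|)$ pairs in $A$ have a common neighbour. Hence
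\[
|A'||A|^2\le\sum_{w\in W}\Bigl(\sum_{x\in A}\bigl(\one[x\text{ fits }w]/\pi_x-1\bigr)\Bigr)^2\le\theta^{1/3}|A|^2|W| .
\]
This contradicts $|W|\le2\theta n$. Thus~\eqref{eq:fail} bounds the probability that the run does not succeed. Without forcing, this bound is $O(a)$ by (H2).

\smallskip\noindent\emph{Marginals.}
Let $y<x$ be twins or neighbours, and force $y$ to take $v$ and $x$ to take $u\ne v$. The probability that the original run succeeds and makes these two choices in ordinary steps equals the expectation, in the forced run, of
\[
\one[\text{success}]\ h_y(v)h_x(u)\prod_{z<y}\bigl(1-h_z(u)-h_z(v)\bigr)\prod_{y<z<x}\bigl(1-h_z(u)\bigr).
\]
By~\eqref{eq:gron} the two products together equal $w_xw_y$, up to an error of mean $O(\hat a)$. By~\eqref{eq:h}, $N^2$ times the expectation is therefore $\PP(v\in C_y,\,u\in C_x)/(\pi_x\pi_y)$, up to the error~\eqref{eq:fail}.

The last event prescribes the colour of $uv$ if $xy$ is an edge. It also requires each of the boundedly many other parents of $x$ and $y$ to land in $N(S)$ for a query $S\subseteq\{u,v\}$. Successive applications of~\eqref{eq:land} show that the quotient is $\varrho(u,v)\pm O(\hat a)$.

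By (H2), the average of~\eqref{eq:fail} over either target, with the other one fixed, is $O(a)$. This proves~\eqref{eq:m2} for both orders of $x$ and $y$. The same argument with one forced step proves~\eqref{eq:m1}, because $x$ is diverted to $u$ with probability $O(a/n)$.
\end{proof}

For later use we note that the bounds on $\E B_x$ and on the probability of success do not need~\eqref{eq:Z} in full. For them it is enough that $\E\sum_{z\in Z}\omega_z=O(a)$.

\subsection{Balancing the degrees}
We embed guests or teams one after another. Each time we first choose the doubled vertices and then condition the run on success. Between runs some vertices \emph{retire}, that is, they leave $U$ for good. The process is \emph{aborted} if more than $C_1\Delta/2$ vertices retire. The choice between twins is an instance of the two-choice paradigm~\cite{ABKU}, and we analyse it with a potential as in~\cite{PTW}.

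\begin{lem}\label{balance}
Suppose that Lemma~\ref{one} applies to every run and that all degrees stay $O(n)$. There is a rule for choosing between twins such that, with probability at least $0.9$, the process is aborted or the union of the guests has balanced degrees.
\end{lem}

\begin{proof}
For a guest vertex $x$ put $\sigma(x)=\deg x-d$, where $d$ is the base degree of its guest. Let $\ell(v)$ be the sum of $\sigma$ over the vertices placed at $v$ so far. The vertices of $X$ contribute nothing. With $\lambda=\zeta/(24T\Delta)$ put
\[
\Phi=\min_{m\in\mathbb R}\sum_{v\in U}\cosh\bigl(\lambda(\ell(v)-m)\bigr).
\]
For the minimising $m$, the function $g(v)=\sinh(\lambda(\ell(v)-m))$ has sum zero on $U$, and $\|g\|_1\ge\Phi-N$.

Of the two positions of a doubled vertex $x$, keep the one with the smaller value of $\sigma(x)g(\cdot)$. The average of $|g(u)-g(v)|$ over $v\in U$ is at least $|g(u)|$. So by~\eqref{eq:m2} the values of $g$ at the two positions differ by at least $(1-O(a))\|g\|_1/N$ in expectation. If $\sigma(x)\neq0$, then $x$ is doubled with probability $\zeta\gg a$. With~\eqref{eq:m1} we obtain
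\[
\E\bigl[\sigma(x)g(\varphi(x))\bigr]\le-\zeta|\sigma(x)|\,\|g\|_1/(4N).
\]

Let $W=\sum|\sigma(x)|\le6DTn$, where the sum is over the current guest or team. The increment of $\ell(v)$ is at most $T\Delta$ in absolute value, and its second moment is at most $3T\Delta W/N$. For $|y|\le1$ we have $\cosh(x+y)\le\cosh x+y\sinh x+y^2\cosh x$. So the new potential has conditional mean at most
\[
\Phi-\frac{\lambda\zeta W}{8N}(\Phi-2N)\le(1-\tau)\Phi+2\tau n,\qquad\text{where }\tau=\frac{\lambda\zeta W}{8n}\le1 .
\]
Retirement does not increase $\Phi$, so $\E\Phi\le2n$ throughout. With probability at least $0.9$ we end with $\sum_{v\in U}|\ell(v)-m|\le20n/\lambda=O(\Delta n)$. The retired vertices contribute another $O(\Delta n)$. Finally, the degree of $v$ is $\ell(v)$ plus the sum of the base degrees of the guests that use $v$, and each padded guest misses only $C_1\Delta$ vertices.
\end{proof}

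\section{Packing the bulk}\label{sec:bulk}

\subsection{Proof of Lemma~\ref{bulk}}
We apply Section~\ref{sec:one} to the colours $G_0,G_1,G_*$, with $p=\beta\eta/2$ and $L=24D+3k$. Choose $\theta$ and $\zeta$ as there, then $\alpha\ll\zeta$, and then $C_1$ large. Initially $p_c=2e(G_c)/n^2$.

In each guest we place $I\setminus X$ last and order the other vertices by degeneracy. A proportion $e(G_*)/(e(G_1)+e(G_*))\in[\beta,3\beta]$ of the edges of $F^\circ$ gets colour $*$. We take these edges at distinct vertices of $I\setminus X$, which is possible as $\beta\ll1/D$.

After each run we delete from $G_1$ and $G_*$ the edges taken by $F^\circ$, including those at discarded twins. We mark the edges of $G_0$ taken by $F$ as used. For $c\in\{1,*\}$ we decrease $p_c$ by $2e_c/n^2$, where $e_c$ is the number of edges of $F^\circ$ of colour $c$. There are at most $4n$ guests, and the densities stay above $p$.

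For a query $S$ put $Y(S)=|N(S)|/n-\pi(S)$.

\smallskip\noindent\textbf{The initial state.}
W.h.p.\ $Y(S)=o(1)$ for all queries without $*$. Moreover, for $c\in\{0,1\}$ the adjacency matrix of $G_c$ w.h.p.\ differs from the constant matrix $p_c$ by $O(\sqrt n)$ in the operator norm~\cite{FK}. Hence, for every set $C\subseteq V$, all but $O(1)$ vertices have $p_c|C|\pm\alpha n/(2L)$ neighbours of colour $c$ in $C$.

Since $\Gamma$ has balanced degrees, only $O(\Delta)$ vertices have a degree in $G_*$ outside $(p_*\pm\alpha/2)n$. We retire them. Start from the $*$-neighbourhood of any other vertex and add one vertex at a time. This shows that only an $O(1/n)$-fraction of all $L$-sets include a query with $|Y(S)|>\alpha$. We also retire the $O(1)$ vertices $u$ for which more than an $\alpha$-fraction of the $L$-sets through $u$ do so. For large $C_1$, at most $C_1\Delta/4$ vertices have retired so far.

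\smallskip\noindent\textbf{One run.}
Suppose (H1) and (H2) hold with parameter $a$, and let $S$ be a query. Let $u\in S$ have colour $c\in\{1,*\}$. By Lemma~\ref{one}, the expected number of $v\in N(S)$ for which $uv$ is deleted is
\[
\frac{2e_c}{p_cn^2}|N(S)|\pm O(a).
\]
The expected number of $v$ that lose two edges to $S$ is $O(n^{-2}\sum_z\deg(z)^2)=O(\delta)$. The quantity $\pi(S)$ decreases by $\pi(S)\sum_u2e_{c(u)}/(p_{c(u)}n^2)+O(n^{-2})$, where the sum is over the same $u$.

So the expected change of $Y(S)$ is at most $C_2(|Y(S)|+a)/n$ in absolute value, where $C_2$ depends only on $D,L,p,\theta$. The actual change is $O(\delta)$, and its absolute value has conditional mean $O(1/n)$.

\smallskip\noindent\textbf{The whole process.}
We follow $Y(S)$ as long as all vertices of $S$ are active. Call $S$ \emph{noisy} once the martingale part of $Y(S)$ has left $[-\alpha,\alpha]$. By Freedman's inequality this happens with probability $e^{-\Omega(1/\delta)}$. We retire $u$ if more than a $\delta/2$-fraction of the $L$-subsets of $V$ through $u$ include a noisy query, or if $u$ has more than $\sqrt\theta\,n/2$ used edges.

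Put $a_j=3\alpha(1+3C_2/n)^j$. By the choice of $\alpha$ we have $a_{4n}\ll\zeta$. We claim that after $j$ runs, every query that is not noisy and started with $|Y(S)|\le\alpha$ satisfies $|Y(S)|\le a_j$. If the claim holds after $i$ runs, then the retirement rules give (H1) and (H2) with $a=2a_i$. So the claim follows by induction from
\[
2\alpha+\sum_{i<j}3C_2a_i/n\le a_j .
\]

By Lemma~\ref{one}, an active vertex receives a vertex of $X$ with probability at most $2\theta$, and a guest uses at most $30D\theta$ edges of $G_0$ at it in expectation. A guest never uses more than $\Delta$ such edges. Hence each vertex retires during the process with probability at most $\delta^{-1}e^{-\Omega(1/\delta)}=o(\delta)$. By Markov's inequality the process is w.h.p.\ not aborted, and Lemma~\ref{balance} completes the proof. \qed

\section{Carrying out the jobs}\label{sec:jobs}

\subsection{Outline}
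In a kit of weight $m$ we identify petal vertices of different members of the team, following the pattern of a device. The tokens then provide $m$ copies of the device, which share their pins but have separate seats. These copies can carry out $m$ jobs from one batch. Each kit attempts this only with a small probability, so that Lemma~\ref{one} remains valid.

\subsection{Proof of Lemma~\ref{jobs}}
Split $G$ at random into $2T+1$ colours of density $p=\rho/(2T+1)$. There are two colours for each position in a team and one \emph{seat colour}. Take $L$ large in terms of $D$, then $\mu\ll a\ll\zeta\ll\theta\ll p,1/L$, and $C_1=1/a$. Edges are deleted as they are used.

We retire a vertex when its degree in the union of the guests exceeds $\sqrt\mu\,n/2$, or when guest vertices of degree above $20D$ contribute more than $1.2m/n$ to it. A team adds at most $T\Delta$ to a degree, so the two upper bounds in the lemma will hold. W.h.p.\ the initial colouring is such that all queries then stay good. Jobs containing a retired vertex are dropped.

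Form teams by Lemma~\ref{teams}, and run the leftover guests singly at the end. In each team keep kits of total weight $(1+o(1))\theta n/(2T)$, and choose each set $X$ to contain their tokens.

To order a team, take the disjoint union of its members without their sets $X$, and contract the petal vertices of each kit to one node. Any $j$ nodes span at most $4D^2T^2j$ edges. So the nodes can be ordered with at most $8D^2T^2$ edges going back from each. We expand this order, keeping twins consecutive.

\smallskip\noindent\textbf{Embedding a team.}
Suppose that every vertex lies in at most $M$ open jobs, where $M\ge\sqrt\delta\,n$. Give each non-empty batch $\cB$ of open jobs the weight $w(\cB)=|\cB|+\Delta$. By tidiness, the batches whose set $A$ contains a given vertex have total weight at most $2M$.

Independently, each kit without a doubled petal vertex chooses at most one batch, taking $\cB$ with probability $aw(\cB)/(2Mn)$. If it does, it \emph{reserves} the set $A$ of the batch and takes an $h$-device for its jobs. The petals of the $i$-th class are identified with petals of the sunflower of the $i$-th member. The guest vertices that thereby become pins are put into $Z$. A kit of weight $m'$ has $m'$ \emph{copies}, each with its own token for every petal. Each copy independently chooses at most one job of $\cB$, taking each with probability $1/(2w(\cB))$, and reserves the set $B$ of that job. Reserved vertices are not free.

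When the kit's turn comes, we place its pins one at a time. The parents of a pin are the parents of the guest vertices that it represents. By property~(i) of a device, no other pin occurs twice among them. A vertex of $W_0$ is \emph{suitable} if it is joined to the image of each parent in the colour~$0$ of the respective member.
\begin{itemize}
\item A terminal takes its intended position if that is suitable and was reserved only once.
\item In all other cases, if the images of the parents are distinct, the pin takes a uniformly random free suitable vertex.
\item If neither rule applies, the pin is \emph{split}: its guest vertices are placed separately, as diverted vertices.
\end{itemize}

At the end we consider each copy that chose a job $(A,B,f)$. It \emph{serves} the job if all of the following hold:
\begin{itemize}
\item no pin of the kit was split, and its terminal pins are in their intended positions;
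\item the pins and core vertices of the kit have distinct images;
\item each vertex of $B$ lies in $W_0$, was reserved only once, and is joined in the seat colour to the images of all core vertices and all non-terminal pins.
\end{itemize}
In this case we place its non-terminal seats on free vertices of $W_0$ that are joined in the seat colour to the images of all pins and core vertices. We put the tokens of the copy on their seats. The other vertices of the sets $X$ are embedded by~(S).

In every state of the device each member is embedded injectively, and the edges between cores and seats are the same. These edges and those of $J_0$ are distinct and have the seat colour. So every filling of a served job can be realised without affecting any other edge. We let $G'$ consist of all edges of the guests other than those of the fillings.

A kit chooses a batch with probability at most $a$, and it chooses one whose set $A$ contains a given vertex with probability at most $a/n$. This gives~\eqref{eq:Z}. The kits that choose a batch have $O(an)$ pins and seats in expectation. Thus Lemma~\ref{one} applies.

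\smallskip\noindent\textbf{The probability of serving a job.}
We claim that, conditioned on success, every open job $(A,B,f)$ is served with probability at least $c_2/M$, where $c_2>0$ does not depend on $\mu$ or $\nu$.

Fix the doubled vertices, and condition on a given copy choosing the job. We still have $\E\sum_{z\in Z}\omega_z=O(a)$. So $\E B_z=O(a)$ for all $z$, and the run succeeds with probability $1-O(a)$.

Another copy of the same kit chooses this job with probability at most $1/2$. Other kits reserve a vertex of $A\cup B$ with probability $O(a)$. Independently of this, $A\cup B\subseteq W_0$ with probability at least $(\theta/3)^k$.

Apart from coincidences of images, which have probability $O(1/n)$, it now suffices that boundedly many vertices land in $N(S)$ for prescribed queries $S\subseteq A\cup B$. These vertices are the core vertices, the non-terminal pins, and the parents of terminals. By Lemma~\ref{sunflower} and property~(i), none of them is a terminal or a pin of another kit. For each of them, $S$ is disjoint from the images of its parents. So each lands as required with conditional probability at least $p^k/2-O(a+B_z)$. For pins this follows from the uniform choice in $W_0$, and for the other vertices from~\eqref{eq:land}.

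Hence, with probability at least some $c_1=c_1(D,p,\theta)>0$, the run succeeds and this copy serves the job. No job is served by two copies. A kit has no doubled petal vertex with probability at least $1/2$, and then each of its copies chooses the job with probability $a/(4Mn)$. Summing over the $\Omega(\theta n)$ copies proves the claim.

\smallskip\noindent\textbf{The rounds.}
Start with $M=\nu n$. In a round we embed $\lceil4M/c_2\rceil$ teams, retire the vertices that still lie in more than $M/2$ open jobs, and halve $M$. A team serves at most $\Delta$ jobs at a vertex. While the vertex lies in more than $M/2$ open jobs, a team serves at least $c_2/2$ of them in expectation. So a vertex retires at the end of the round with probability $e^{-\Omega(M/\Delta)}$. The sum of these probabilities over all rounds with $M\ge\sqrt\delta\,n$ is $o(\delta)$.

There are at least $\mu n/(4DT)$ teams. Since $\nu\ll\mu$, at least half of them remain when $M$ drops below $\sqrt\delta\,n$. We embed these with $M=\sqrt\delta\,n$. Each job stays open with probability $e^{-\Omega(1/\sqrt\delta)}=o(\delta)$.

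It remains to consider the first two retirement rules. There are at most $8\mu n$ guests, and by~\eqref{eq:m1} each adds at most $11D$ to a given degree in expectation. In a guest $F$, at most $e(F)/(10D)$ vertices have degree above $20D$. They span at most $e(F)/10$ edges, so their degrees sum to at most $1.1e(F)$. Their expected contributions to a given degree therefore total at most $1.15m/n$. By Freedman's inequality, a vertex retires under one of these rules with probability $e^{-\Omega(1/\delta)}$.

So w.h.p.\ fewer than $\Delta$ vertices retire, and all but $O(\Delta n)$ jobs are served. Lemma~\ref{balance} completes the proof. \qed

\section{Building the absorber}\label{sec:abs}

\subsection{Outline}
The difference of two regular orientations is a matrix whose row and column sums vanish. We first write every such matrix as a combination of signed $4$-cycles from a fixed small family. Many of these $4$-cycles share pairs of vertices. We then replace the shared pairs by private paths of length three, in the spirit of the fake edges of~\cite{DP}.

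There is an absolute constant $q$ with the following property; see~\cite{Bo} for large $j$, and take complete graphs for small $j$. For every $j$ there is a graph on $j$ vertices with maximum degree at most $q$, which is $q$-regular if $j$ is large, and in which at least $|S|$ edges leave every set $S$ with $|S|\le j/2$. We call these graphs \emph{expanders} and put $k=16q+4$.

Let $\partial$ be the signed incidence matrix of an expander. By the max-flow min-cut theorem, every integer vector with sum zero and entries bounded by $x$ equals $\partial z$ for an integer flow $z$ bounded by $x$. We need the following refinement, which also holds if parallel edges are added.

\begin{lem}\label{share}
Let $\alpha_1,\dots,\alpha_j$ be integer vectors with sum zero and entries $O(x)$, where $x\ge1$. Let $z$ be an integer flow with entries $O(jx)$ and $\partial z=\sum\alpha_i$. Then $z=\sum z_i$ for integer flows $z_i$ with entries $O(x)$ and $\partial z_i=\alpha_i$.
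\end{lem}

\begin{proof}
Choose flows $y_i$ with entries $O(x)$ and $\partial y_i=\alpha_i$. By repeated use of the integrality theorem for circulations, $z-\sum y_i$ is a sum of $j$ integer circulations, each a rounding of $(z-\sum y_i)/j$. Add one of them to each $y_i$.
\end{proof}

\subsection{Proof of Lemma~\ref{absorber}}
In this proof implicit constants are absolute. Put $g=\lceil\ln^2(1/\delta)\rceil$ and $h=\lceil4\gamma g\rceil$. Divide $V$ into \emph{groups} of between $g$ and $2g$ vertices, and divide each group into two halves.

To obtain $R^*$, delete all edges between a vertex and a group whenever there are more than $h$ of them. A given pair is deleted with probability $e^{-\Omega(\gamma g)}\le\delta^2$. At a fixed vertex, the deletions are independent for different groups. So the bounds on $R\setminus R^*$ hold w.h.p. Also, w.h.p.\ all degrees and codegrees in $H$ are $(\beta+o(1))n$ and $(\beta^2+o(1))n$.

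Fix one $2r$-factor of $R^*$ with an Eulerian orientation as the \emph{default}. Given any other $2r$-factor $R'$, orient it in the same way. Let $\Psi$ be its adjacency matrix minus that of the default. Then $\Psi$ has entries in $\{0,\pm1\}$, is supported on the arcs of $R^*$, and has \emph{zero margins}, meaning that all its row and column sums vanish.

\smallskip\noindent\textbf{Localising $\Psi$.}
Take a $q$-regular expander on the set of groups. For groups $P,Q$, let $\sigma_{PQ}=O(hg)$ be the sum of $\Psi$ over $P\times Q$. The matrix $\sigma$ has zero margins. Apply Lemma~\ref{share} with $z=0$ to its rows. For each edge of the expander, the values of the resulting flows form a vector indexed by $P$ with sum zero, and we write this vector as a boundary as well. This gives integers $c_{ee'}=O(hg)$, indexed by pairs of edges, such that
\[
\sigma_{PQ}=\sum_{e,e'}\partial_{Pe}\,\partial_{Qe'}\,c_{ee'} .
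\]

Fix $P$, and replace each edge $e'$ by parallel copies $(e,e')$, one for each $e\ni P$. Then $\partial_{Pe}c_{ee'}$ is a flow with boundary $(\sigma_{PQ})_Q$. Lemma~\ref{share} splits it into flows $z_u=O(h)$, for $u\in P$, such that the boundary of $z_u$ at $Q$ is $\sum_{v\in Q}\Psi(u,v)$. Symmetrically, for fixed $Q$ we split $\partial_{Qe'}c_{ee'}$ into flows $z'_v=O(h)$, for $v\in Q$, such that the boundary of $z'_v$ at $P$ is $\sum_{u\in P}\Psi(u,v)$.

For each block $P\times Q$ fix a \emph{hub} $(x,y)$, with $x$ in the first half of $P$ and $y$ in the second half of $Q$. By choosing cyclically we ensure that every vertex occurs in $O(n/g^2)$ hubs. The \emph{cross} of the block consists of its row $x$ and its column $y$.

Let $e\ni P$ and $e'\ni Q$. There is an integer matrix supported on the cross of $P\times Q$ with row sums $\partial_{Qe'}z_u(e,e')$ and column sums $\partial_{Pe}z'_v(e,e')$, since both lists add up to $\partial_{Pe}\partial_{Qe'}c_{ee'}$. Let $\Psi_{ee'}$ be the sum of these matrices over the four choices of $P\in e$ and $Q\in e'$. It has zero margins. So does the restriction of $\Psi-\sum\Psi_{ee'}$ to each block.

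We have written $\Psi$ as a sum of \emph{local} matrices with zero margins, each supported on one or four blocks. Their entries have bounds that do not depend on $\Psi$. The bounds are $O(hg)$ at hubs, $O(h)$ elsewhere on crosses, $1$ on the other arcs of $R^*$, and $0$ otherwise.

\smallskip\noindent\textbf{Squares.}
A \emph{square} is a non-zero matrix $(\one_u-\one_x)(\one_v-\one_y)^{\mathsf T}$. Its \emph{corners} are the four pairs in its support. For any $x$ and $y$, a matrix $\Psi'$ with zero margins equals
\[
\sum_{u,v}\Psi'(u,v)(\one_u-\one_x)(\one_v-\one_y)^{\mathsf T}.
\]
For each local matrix let $(x,y)$ be the hub of one of its blocks, and take as many copies of each such square as the bound on the entry $(u,v)$. We obtain a fixed family of squares such that every $\Psi$ is a combination of them with coefficients in $\{0,\pm1\}$.

A vertex occurs in $O(h\cdot n/g+hg\cdot n/g^2)=O(\gamma n)$ squares, and a pair is a corner of $O(g^2)$ squares. Call a square \emph{degenerate} if $\{u,x\}$ meets $\{v,y\}$. Such squares arise from only $O(n/g)$ local matrices. Hub rows and hub columns lie in different halves, so each of these matrices yields $O(h)$ of them. Hence there are $O(n)$ degenerate squares.

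\smallskip\noindent\textbf{Nodes and wires.}
Create a \emph{node} for each square in the family, and one for each of the two orientations of each edge of $R^*$. The only corner of an arc node is the arc itself. For each pair $(u,v)$, join the nodes with this corner by an expander, and replace every edge of the expander by two \emph{wires of type $(u,v)$}.

A wire is a path $uv^*u^*v$, where for now $u^*$ and $v^*$ are new vertices. Its \emph{outer part} is $\{uv^*,u^*v\}$ and its \emph{inner part} is $\{u^*v^*\}$. One of the two nodes of the wire holds the outer part, and the other holds the inner part. By default, each of the two nodes holds the outer part of exactly one of the two parallel wires. An arc node also holds its edge if the arc belongs to the current orientation.

Exchanging an inner part for an outer part changes the degrees in the graph held by a node exactly as adding the edge $uv$ would. Given $\Psi$ and a pair $(u,v)$, we prescribe a gain in outer parts of type $(u,v)$ for each node with this corner. For a square node it is its coefficient times its entry at $(u,v)$. For the arc node it is $-\Psi(u,v)$. These gains lie in $\{0,\pm1\}$ and sum to zero, so they are realised by a flow bounded by $1$.

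As squares have zero margins, every node now holds a graph with its default degrees. These graphs partition the edges of $R'$ and of all wires.

The graph held by a node is bipartite. Its class $A$ consists of the first coordinates of its corners and the vertices $u^*$ of its wires. Its class $B$ consists of the second coordinates and the vertices $v^*$. Unless the node is a degenerate square, these sets are disjoint, and $|A|+|B|\le k$.

\smallskip\noindent\textbf{Embedding the wires.}
We map the wires edge-disjointly into $H$, treating the first coordinates $u$ one by one. Split the wires with first coordinate $u$ into $O(g^2)$ \emph{bunches}, such that the second coordinates within a bunch are distinct. Their vertices $u^*$ will come from a list $\Lambda(u)$ of length at most $\lambda=O(g^3)$.

Call a vertex \emph{full} if it is an interior vertex of at least $\sqrt\gamma\,n$ wires or lies in at least $\lambda/\sqrt\gamma$ lists. At all times $O(\sqrt\gamma\,n)$ vertices are full, and $O(\sqrt\gamma\,n)$ edges are used at each vertex.

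A vertex is \emph{admissible} for a wire of type $(u,v)$ if it is not full, differs from $u$, is joined to $v$ by an unused edge of $H$, and is not yet in the class $B$ of either node of the wire. Each wire has at least $\beta n/2$ admissible vertices. So some vertex is admissible for at least a $\beta/2$-fraction of the unplaced wires of the bunch. Add it to $\Lambda(u)$, make it the vertex $u^*$ of all these wires, and use the edges $u^*v$. Then choose their vertices $v^*$ one by one. Each is a common neighbour of $u$ and $u^*$ via unused edges of $H$ that is not full and does not yet occur in the two nodes. There are at least $\beta^2n/2$ choices.

After $\lceil(2/\beta)\ln(1/\delta)\rceil\le g$ repetitions, at most a $\delta$-fraction of the bunch is unplaced. Let $H_0$ be the union of the placed wires. Discard the degenerate squares and the nodes with an unplaced wire. These are $O(\Delta n)$ nodes, and each holds $O(1)$ edges. Every other node is a job. For every $R'$, the graphs held by these nodes are edge-disjoint fillings that cover all but $O(\Delta n)$ edges of $H_0\cup R'$.

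It remains to check tidiness. Each vertex lies in at most $2\sqrt\gamma\,n+O(\gamma n)\le3\sqrt\gamma\,n$ jobs. The class $A$ of a job consists of one or two first coordinates, from equal or adjacent groups, and at most $8q$ vertices from their lists. So a given vertex lies in $g^{O(1)}$ different sets $A$.

For given $A$ and $v$, only $O(g^2)$ jobs with this set $A$ have $v\in B$. Indeed, such a job has a corner in $A\times\{v\}$ or a wire that uses an edge between $A$ and $v$. A greedy colouring therefore splits the jobs with a given $A$ into $O(g^2)$ batches. Since $g^{O(1)}\le\delta^{-1/2}$, the family is $3\sqrt\gamma$-tidy. \qed

\begin{thebibliography}{99}

\bibitem{ABCHPT} P. Allen, J. B\"ottcher, D. Clemens, J. Hladk\'y, D. Piguet, and A. Taraz, \emph{The tree packing conjecture for trees of almost linear maximum degree}, arXiv:2106.11720.

\bibitem{ABCT} P. Allen, J. B\"ottcher, D. Clemens, and A. Taraz, \emph{Perfectly packing graphs with bounded degeneracy and many leaves}, arXiv:1906.11558.

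\bibitem{ABHP} P. Allen, J. B\"ottcher, J. Hladk\'y, and D. Piguet, \emph{Packing degenerate graphs}, Adv. Math. \textbf{354} (2019), 106739; corrected version arXiv:1711.04869.

\bibitem{ABKU} Y. Azar, A. Z. Broder, A. R. Karlin, and E. Upfal, \emph{Balanced allocations}, SIAM J. Comput. \textbf{29} (1999), 180--200.

\bibitem{Bo} B. Bollob\'as, \emph{The isoperimetric number of random regular graphs}, European J. Combin. \textbf{9} (1988), 241--244.

\bibitem{BHPT} J. B\"ottcher, J. Hladk\'y, D. Piguet, and A. Taraz, \emph{An approximate version of the tree packing conjecture}, Israel J. Math. \textbf{211} (2016), 391--446.

\bibitem{DP} M. Delcourt and L. Postle, \emph{Refined absorption: a new proof of the existence conjecture}, arXiv:2402.17855.

\bibitem{FLM} A. Ferber, C. Lee, and F. Mousset, \emph{Packing spanning graphs from separable families}, Israel J. Math. \textbf{219} (2017), 959--982.

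\bibitem{FS} A. Ferber and W. Samotij, \emph{Packing trees of unbounded degrees in random graphs}, J. Lond. Math. Soc. \textbf{99} (2019), 653--677.

\bibitem{Fr} D. A. Freedman, \emph{On tail probabilities for martingales}, Ann. Probab. \textbf{3} (1975), 100--118.

\bibitem{FK} Z. F\"uredi and J. Koml\'os, \emph{The eigenvalues of random symmetric matrices}, Combinatorica \textbf{1} (1981), 233--241.

\bibitem{GJKKO} S. Glock, F. Joos, J. Kim, D. K\"uhn, and D. Osthus, \emph{Resolution of the Oberwolfach problem}, J. Eur. Math. Soc. \textbf{23} (2021), 2511--2547.

\bibitem{GL} A. Gy\'arf\'as and J. Lehel, \emph{Packing trees of different order into $K_n$}, Combinatorics (Keszthely, 1976), North-Holland, 1978, 463--469.

\bibitem{JKKO} F. Joos, J. Kim, D. K\"uhn, and D. Osthus, \emph{Optimal packings of bounded degree trees}, J. Eur. Math. Soc. \textbf{21} (2019), 3573--3647.

\bibitem{KS} P. Keevash and K. Staden, \emph{The generalised Oberwolfach problem}, J. Combin. Theory Ser. B \textbf{152} (2022), 281--318.

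\bibitem{KKOT} J. Kim, D. K\"uhn, D. Osthus, and M. Tyomkyn, \emph{A blow-up lemma for approximate decompositions}, Trans. Amer. Math. Soc. \textbf{371} (2019), 4655--4742.

\bibitem{Ma} W. Mader, \emph{Homomorphieeigenschaften und mittlere Kantendichte von Graphen}, Math. Ann. \textbf{174} (1967), 265--268.

\bibitem{MRS} S. Messuti, V. R\"odl, and M. Schacht, \emph{Packing minor-closed families of graphs into complete graphs}, J. Combin. Theory Ser. B \textbf{119} (2016), 245--265.

\bibitem{MPS} R. Montgomery, A. Pokrovskiy, and B. Sudakov, \emph{A proof of Ringel's conjecture}, Geom. Funct. Anal. \textbf{31} (2021), 663--720.

\bibitem{PTW} Y. Peres, K. Talwar, and U. Wieder, \emph{Graphical balanced allocations and the $(1+\beta)$-choice process}, Random Structures Algorithms \textbf{47} (2015), 760--775.

\end{thebibliography}

\end{document}
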